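\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Pt}{\mathsf P_t}
\newcommand{\Gab}{G^{\rm ab}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title[Rational points on homogeneous spaces]
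{The Manin--Peyre conjecture for compactifications of affine homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected semisimple group over a number field and $H$ any
connected semisimple subgroup. We prove Manin's conjecture, with Peyre's
constant and equidistribution, for every smooth projective compactification
of $G/H$ to which the actions of $G$ and of the connected centralizer of $H$
extend. Many reductive subgroups $H$ are allowed as well.

The group $G$ need not be split, the space $G/H$ need not be spherical, and
its rational points may fill infinitely many orbits.
\end{abstract}
\maketitle

\section{Introduction}

Let us first look at quadratic forms. By a classical count of lattice points,
{\it the non-degenerate quadratic forms on $\Q^n$, taken up to scalars and
ordered by height, are equidistributed in the adelic points of the projective
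space of all quadratic forms}.

For odd $n\geq 3$, this is a statement about one compactification of the
symmetric space ${\rm PGL}_n/{\rm SO}_n$. Manin's conjecture \cite{FMT}, in
the form given by Peyre \cite{Pe1}, predicts a similar statement for the
others. To use the group action, one counts the points of an orbit by
equidistributing periods of its stabilizer \cite{DRS}, \cite{EM}. The polar
decomposition of Benoist and Oh \cite{BO1} was designed for this method, and
it led to the count of $S$-integral points on symmetric spaces \cite{BO2}.
Rational points are harder, because they usually fill infinitely many orbits:
above, there is one for each similarity class of forms. In this paper we
count all the orbits at once, on spaces that need not be symmetric.

Our setting is the following. Let $k$ be a number field with ring of adeles
$\A$, let $G$ be a connected reductive $k$-group, $H$ a proper connected
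reductive $k$-subgroup, and $S=[H,H]$. We assume:
\begin{enumerate}
\item[(A)] $G=[G,G]\,H$;
\item[(B)] the connected centralizer $Z_G(S)^\circ$ is contained in $H\,Z(G)$.
\end{enumerate}
A {\it compactification} of $U=G/H$ is a smooth projective $G$-variety $X$
over $k$ which contains $U$ as a dense orbit. Let $\rho$ be the rank of
$\Pic X$. An adelic metric on $-K_X$ defines a height $\mathsf H$ and a
Tamagawa measure $\tau_{\mathsf H}$ on $X(\A)$. Peyre's constants
$\alpha(X)$ and $\beta(X)$ are recalled in section \ref{secpeyre}.

\begin{Thm}\label{thmain}
Assume {\rm (A)} and {\rm (B)}, and let $X$ be any compactification of $U$.
For every continuous function $f$ on $X(\A)$,
$$
\lim_{B\to\infty}\frac{1}{B(\log B)^{\rho-1}}
\sum_{x\in U(k),\ \mathsf H(x)\leq B} f(x)
=\alpha(X)\,\beta(X)\int_{X(\A)^{\Br}} f\,d\tau_{\mathsf H}\; .
$$
\end{Thm}

With $f=1$ this is the Manin--Peyre conjecture for $X$. No point of the open
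orbit has to be removed.

\begin{Cor}\label{corss}
Let $G$ be a connected semisimple $k$-group and $H$ any proper connected
semisimple $k$-subgroup. The conclusion of Theorem \ref{thmain} holds for
every compactification of $G/H$ to which the right action of $Z_G(H)^\circ$
extends. In particular it holds for every compactification when $Z_G(H)$ is
finite.
\end{Cor}

Theorem \ref{thmain} also applies to every symmetric space
$G/(G^\sigma)^\circ$ of a semisimple group which has no factor of type
${\rm SL}_2/\text{torus}$. Most of the varieties it covers are not
spherical. One of them is the Hilbert scheme of twisted cubics.

The closest earlier result is due to Gorodnik and Oh \cite{GO}. They assume
that $G$ and $H$ are semisimple, that $H$ is a maximal connected subgroup,
and that $U(k)$ is a finite union of $G(k)$-orbits. They obtain the order of
magnitude of the counting function, and an asymptotic formula when $G$ is
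simply connected. They single out the finiteness of the number of orbits as
the assumption one would most like to remove. Theorem \ref{thmain} needs
neither this finiteness, nor maximality, nor simple connectedness, and it
identifies the constant. Other line bundles are treated in Theorem
\ref{thbig}. Wonderful compactifications of adjoint groups were treated in
\cite{STT} and \cite{GMO}, the spaces $G^n/G$ in \cite{GTT}, and certain
spherical varieties of semisimple rank one in \cite{BBDG}.

We deduce Theorem \ref{thmain} from a finer statement, in which all heights
are prescribed at once. Let $h(x)\in\p=\Hom(\Pic X,\R)$ be the logarithmic
multi-height of $x$ and $\kappa=-K_X$. For $t\in \p$, define a measure on
$\Omega=X(\A)\times\p$ by
$$
m_t=e^{-\langle t,\kappa\rangle}\sum_{x\in U(k)}\delta_{(x,\,h(x)-t)}\; .
$$

\begin{Thm}\label{thmulti}
Assume {\rm (A)} and {\rm (B)}. Let $t$ go to infinity in a closed subcone of
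the interior of the dual effective cone. Then $m_t$ converges vaguely to
$$
\mu=\beta(X)\,\tau|_{X(\A)^{\Br}}\otimes e^{\langle s,\kappa\rangle}ds\; .
$$
\end{Thm}

This answers Question 4.8 of \cite{Pe2} for these varieties.

The proof has three steps. First we average $m_t$ over $G(k)\backslash G(\A)$.
The theory of Tamagawa numbers then sums over all orbits exactly, and the
average converges to $\mu$. Next we show that the average is made of
equidistributed periods of the groups $S$. For this we prove that a typical
point has no intermediate subgroup of small height. This rules out both
escape of mass and accumulation on subvarieties. Finally we remove the
automorphic characters of $G$ by changing the group which acts on $U$.

Section \ref{secheights} fixes the notation for heights. Section
\ref{secstructure} gathers facts on homogeneous spaces over number fields,
and section \ref{secperiods} facts on adelic periods. The theorems are proved
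in section \ref{secproof}. Examples, and the limits of the method, are
discussed in section \ref{secexamples}, which can be read first.

\medskip
\noindent{\footnotesize
Several ideas are borrowed. The dynamical input is the equidistribution
theorem of \cite{GO}, which rests on Ratner's theorems. The mass formula is
that of Borovoi and Rudnick \cite{BR}. The volume computation follows
Chambert-Loir and Tschinkel \cite{CLT}. The non-divergence criterion is an
adelic form of that of Dani and Margulis \cite{DM}. The bigness of $-K_X$ is
known, see \cite{HTT}. For toric varieties, the passage from multi-heights to
the anticanonical height is made in \cite{Bon}.}

\section{Heights and Tamagawa measures}\label{secheights}

Absolute values are normalized so that the product formula holds, and $q_v$
is the order of the residue field at a finite place $v$. We put $n=\dim X$
and let $x_0$ be the base point of $U$.

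\subsection{Multi-heights}
Since $X$ is unirational, $\Pic X$ is free of finite rank. Choose line
bundles forming a basis, and adelic metrics on them. Every line bundle $L$
then carries an adelic metric, unique up to an automorphism of $L$. The
formula
$$
\langle h(x),L\rangle=-\sum_v\log\|\ell\|_v\; ,\qquad 0\neq\ell\in L_x(k),
$$
defines $h(x)\in\p$. The Lebesgue measure of $\p$ is normalized by the
lattice dual to $\Pic X$. Let $\cC\subset\p$ be the dual of the effective
cone.

The variety $U$ is affine, so $X\smallsetminus U$ is a divisor. Let $I$ be
the set of its $k$-irreducible components. For $D\in I$, let $k_D$ be the
algebraic closure of $k$ in $k(D)$ and $s_D$ the canonical section of
$\cO(D)$. For $y\in U(\A)$ and $t\in\p$ we set
$$
h_I(y)=\Big(-\sum_v\log\|s_D(y_v)\|_v\Big)_{D\in I}\; ,\qquad
t_I=(\langle t,D\rangle)_{D\in I}\; .
$$

\begin{Lem}\label{lemcone}
\begin{enumerate}
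\item[(a)] The map $t\mapsto t_I$ from $\p$ to $\R^I$ is onto.
\item[(b)] The class $\kappa$ is big.
\item[(c)] If $L$ is effective, $\langle h(x),L\rangle$ is bounded below on
$U(k)$.
\end{enumerate}
\end{Lem}

\begin{proof}
(a) By (A), a semisimple group is transitive on $U_{\bar k}$. Hence the units
on $U$ are constant, and the classes $D$ are linearly independent.

(b) Some exterior product of $n$ vector fields coming from $G$ is a non-zero
section of $-K_X$. It vanishes on the boundary. The divisor $\sum D$ is big
because $U$ is affine.

(c) The base locus of $L$ is $G$-stable, so it does not meet $U$.
\end{proof}

We write $t\to\infty$ when $t$ goes to infinity as in Theorem \ref{thmulti}.
In that case $\langle t,L\rangle\to+\infty$ for every non-zero effective
class $L$.

\subsection{Peyre's constant}\label{secpeyre}
The metric on $-K_X$ defines a finite measure $\tau_v$ on each $X(k_v)$. For
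a Galois lattice $\Lambda$, let $L_v(\Lambda)$ be the local factor at $1$ of
its Artin $L$-function, with $L_v=1$ at infinite places. Let $L^*(\Lambda)$
be the leading coefficient at $1$. The Tamagawa measure \cite{Pe1} is
$$
\tau=|d_k|^{-n/2}\,L^*(\Pic X_{\bar k})\prod_v L_v(\Pic X_{\bar k})^{-1}\tau_v\; ,
$$
where $d_k$ is the discriminant of $k$. We set
$$
\alpha(X)=\frac1{(\rho-1)!}\int_{\cC}e^{-\langle t,\kappa\rangle}dt\; ,
\qquad \beta(X)=|\Br X/\Br k|\; .
$$
For a Brauer class $b$ and an adelic point $y$, put
$b(y)=\exp(2\pi i\sum_v{\rm inv}_v\,b(y_v))$. The sum of the functions $b$
over $\Br X/\Br k$ is $\beta(X)$ times the characteristic function of the
Brauer--Manin set $X(\A)^{\Br}$.

\section{Structure of homogeneous spaces}\label{secstructure}

For a connected reductive $k$-group $M$, let $X^*(M)$ be its group of
$k$-characters and $\widehat M$ the Galois lattice of all its characters. Let
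$M(\A)^1$ be the common kernel of the $|\chi|$, $\chi\in X^*(M)$. We put
$[M]=M(k)\backslash M(\A)^1$ and endow it with the Tamagawa measure.

For $x\in U$, let $H_x$ be the stabilizer of $x$ and $S_x=[H_x,H_x]$. Let
$T$ be the connected center of $H$. If $x=gx_0$ and $z\in T$, the element
$z_x=gzg^{-1}$ does not depend on $g$. Thus $z\mapsto z_x$ identifies $T$
with the connected center of $H_x$, over the field of definition of $x$.

\subsection{Quasi-trivial groups}
Put $G_0=[G,G]$ and $\Gab=G/G_0$. The group $G$ is {\it quasi-trivial} if
$G_0$ is simply connected and $\Gab$ is a product of tori
$\Res_{k_i/k}\mathbb G_m$.

\begin{Prop}\label{proqt} {\bf \cite{CT}}
\begin{enumerate}
\item[(a)] Every connected reductive $k$-group is the quotient of a
quasi-trivial one by a central torus.
\item[(b)] If $G$ is quasi-trivial, then $\Pic G=0$, the unramified Brauer
group of $G$ is $\Br k$, the set $H^1(k_v,G)$ is trivial for finite $v$, and
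$H^1(k,G)\to\prod_vH^1(k_v,G)$ has trivial kernel.
\end{enumerate}
\end{Prop}

Extending $G$ and $H$ by a central torus preserves $U$, (A) and (B).
{\it From now on $G$ is quasi-trivial.} By Kneser's theorem, the Hasse
principle for $G_0$ and real approximation,
\begin{equation}\label{eqab}
G(\A)^1/G(k)G_0(\A)=[\Gab]\; ,
\end{equation}
and this group is compact.

Since $\Pic G=0$, every line bundle on $X$ can be linearized. We get two
exact sequences of lattices
\begin{equation}\label{eqpic}
\begin{gathered}
0\to X^*(G)\to\Pic^GX\to\Pic X\to 0\; ,\\
0\to\Z^I\to\Pic^GX\to X^*(H)\to0\; ,
\end{gathered}
\end{equation}
and their analogues over $\bar k$. The group $G(\A)^1$ acts continuously on
$\Omega$ by $g(x,s)=(gx,s+c(g,x))$, where
$$
\langle c(g,x),L\rangle=-\sum_v\log\big(\|g_v\ell_v\|_v/\|\ell_v\|_v\big)\; ,
\qquad 0\neq\ell_v\in L_{x_v}\; .
$$
This does not depend on the linearization of $L$. The measures $m_t$ are
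$G(k)$-invariant. For $g\in G(\A)^1$ and $x\in U(k)$, we define $h(g,x)$ by
$$
g^{-1}(x,h(x))=(g^{-1}x,h(g,x))\; .
$$
Then $h(g,x)_I=h_I(g^{-1}x)$. Replacing $g$ by $g'g$ with $g'\in H_x(\A)^1$
changes neither $g^{-1}x$ nor $h(g,x)$.

\subsection{The mass formula}
We write $\ker^1(M)$ for the kernel of $H^1(k,M)\to\prod_vH^1(k_v,M)$.

\begin{Prop}\label{probr}
\begin{enumerate}
\item[(a)] The finite group $\Pic H$ is identified with the kernel of
$\Br U\to\Br G$. It contains every class of $\Br X$ which vanishes at $x_0$.
\item[(b)] An orbit $G(\A)y$ in $U(\A)$ contains a rational point $x$ if and
only if $b(y)=1$ for all $b\in\Pic H$. It then contains exactly
$|\ker^1(H_x)|$ orbits of $G(k)$ in $U(k)$.
\item[(c)] ${\rm vol}\,[H_x]=|\Pic H|/|\ker^1(H_x)|$ for $x\in U(k)$, and
${\rm vol}\,[G]=1$.
\end{enumerate}
\end{Prop}

The first claim of (a) is the exact sequence of \cite[6.10]{Sa} and
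\cite[2.8]{BD}, with $\Pic G=0$. The second holds because a class of $\Br X$
pulls back to an unramified class on $G$. Claim (b) follows from Kottwitz's
exact sequence
$$
H^1(k,H)\to\bigoplus_vH^1(k_v,H)\to\Hom(\Pic H,\Q/\Z)
$$
and Proposition \ref{proqt}(b); see \cite[\S3]{CTX} and \cite{BR}. Claim (c)
is \cite[10.1]{Sa} together with Weil's conjecture on Tamagawa numbers
\cite{Ko}, since $H_x$ is an inner form of $H$.

Let $\omega$ be an invariant volume form on $U$. Its divisor is
$-\sum\kappa_DD$, so that $\kappa=\sum\kappa_DD$. The quotient of the
Tamagawa measures of $G$ and $H$ is the measure
$$
dy=|d_k|^{-n/2}\,\frac{L^*(\widehat H)}{L^*(\widehat G)}\prod_v\lambda_v|\omega|_v\; ,
\qquad\lambda_v=\frac{L_v(\widehat G)}{L_v(\widehat H)}\; ,
$$
on $U(\A)$. We give the fibers of $\p\to\R^I$ the measure $ds$ whose integral
over $\R^I$ is the Lebesgue measure of $\p$.

\begin{Cor}\label{cormass}
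For every Borel function $\Phi\geq0$ on $U(\A)\times\p$,
\begin{multline*}
\int_{[G]}\sum_{x\in U(k)}\Phi(g^{-1}x,h(g,x))\,dg\\
=\int_{U(\A)}\Big(\sum_{b\in\Pic H}b(y)\Big)\int_{s_I=h_I(y)}\Phi(y,s)\,ds\,dy\; .
\end{multline*}
\end{Cor}

\begin{proof}
The $G(k)$-orbit of $x$ contributes an integral over
$H_x(k)\backslash G(\A)^1$. By (A), $G(\A)=H_x(\A)G(\A)^1$. So the map
$g\mapsto(g^{-1}x,h(g,x))$ sends this space onto
$\{(y,s)\mid y\in G(\A)x,\ s_I=h_I(y)\}$, and its fibers are translates of
$[H_x]$. By \eqref{eqpic}, the image measure is ${\rm vol}\,[H_x]\,ds\,dy$.
Now sum over the orbits, using (b) and (c) of Proposition \ref{probr}.
\end{proof}

\subsection{Subgroups containing $S$}
Assumption (B) is used only through the next lemma, in which we work over
$\bar k$. Its tangent space argument goes back to Richardson.

\begin{Lem}\label{lemfix}
Let $\cO$ be the conjugacy class of a proper connected subgroup of $G_0$, and
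let $\cO_S$ be the closed subset of those $M\in\cO$ which contain $S$.
\begin{enumerate}
\item[(a)] $\cO_S$ is a finite union of $T$-orbits, each open and closed in
$\cO_S$.
\item[(b)] If $\cO$ consists of parabolic subgroups, $H$ normalizes every
$M\in\cO_S$.
\item[(c)] No $M\in\cO_S$ is normal in $G$.
\end{enumerate}
\end{Lem}

\begin{proof}
Since $H=ST$, assumption (B) gives $Z_G(S)^\circ=T\,Z(G)^\circ$. Let $N$ be
the normalizer of $M\in\cO_S$. The tangent space to $\cO_S$ at $M$ lies in
$({\rm Lie}\,G/{\rm Lie}\,N)^S$. As $S$ is reductive, this space is the image
of ${\rm Lie}\,Z_G(S)$. So every $T$-orbit in $\cO_S$ is open, which proves
(a). In case (b) these orbits are both affine and projective, hence they are
points. In (c), a proper normal subgroup of $G_0$ commutes with a simple
factor, whereas $Z_G(S)^\circ$ is a torus.
\end{proof}

\section{Adelic periods}\label{secperiods}

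By a {\it pair} we mean an element $(g,x)$ of $G(\A)^1\times U(k)$, taken
modulo the diagonal action of $G(k)$.

\subsection{Periods and heights of subgroups}
Let $\widetilde S_x$ be the simply connected cover of $S_x$. The {\it period}
$\nu_{g,x}$ is the image in $[G]$ of the probability measure of
$[\widetilde S_x]$ under $g'\mapsto g'g$.

Let $\g$ be the Lie algebra of $G_0$, and fix adelic norms on its exterior
powers. For a connected $k$-subgroup $M$ of $G_0$, let $w_M$ be a rational
vector spanning the top exterior power of its Lie algebra. We set
$$
\hgt_g(M)=\prod_v\|g_v^{-1}w_M\|_v\; .
$$
If $S_x\subset M$, this height is unchanged when $g$ is multiplied on the
left by an element of $S_x(\A)$. We say that $(g,x)$ is {\it $R$-special} if
there is a connected $k$-subgroup $M$ with
$$
S_x\subset M\subsetneq G_0\quad\text{and}\quad\hgt_g(M)\leq R\; .
$$

By \eqref{eqab}, every pair has a representative $(g_0g_1,x)$ with
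$g_0\in G_0(\A)$ and $g_1$ in a fixed compact set. Right translation by
$g_1$ changes all heights by bounded factors. So in the proofs of this
section we may take $g\in G_0(\A)$.

\subsection{Non-divergence}
Here we view $G_0$ and $S_x$ as $\Q$-groups, by restriction of scalars. If
$W$ is a $\Q$-vector space with an adelic norm, $0\ne w\in W$ and
$g\in{\rm GL}(W\otimes\A_\Q)$, we put $\|w\|_g=\prod_v\|g_v^{-1}w\|_v$. For a
subspace $\Delta$, let $\cov_g(\Delta)$ be this quantity for a generator of
its top exterior power. Let $\delta(g)$ be the minimum of $\|w\|_g$.

\begin{Prop}\label{prokt} {\bf \cite[Theorem 6.3]{KT}}
Given $W$ and a prime $p$, there are $C,c>0$ with the following property. Let
$u$ be a one-parameter unipotent subgroup of ${\rm GL}(W\otimes\Q_p)$, let
$\mathcal B\subset\Q_p$ be a ball, and let $0<\eps<\eta<1$. If
$\sup_{s\in\mathcal B}\cov_{gu(s)}(\Delta)\geq\eta$ for all subspaces
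$\Delta\ne0$, then
$$
|\{s\in\mathcal B\mid\delta(gu(s))<\eps\}|\leq C(\eps/\eta)^c\,|\mathcal B|\; .
$$
\end{Prop}

\begin{Lem}\label{lemshort}
Let $W$ be a $\Q$-representation of $G_0$ and $\eps>0$. There is $\eta>0$
such that, if $g\in G_0(\A)$, $0\neq w\in W$ and $\|w\|_g<\eta$, then the
stabilizer of $w$ lies in a proper parabolic $k$-subgroup $P$ with
$\hgt_g(P)\leq\eps$.
\end{Lem}

\begin{proof}
For $\eta$ small, the product formula forces the homogeneous generators of
the algebra of invariants to vanish at $w$. So $w$ is unstable. We use the
theory of optimal cocharacters (\cite{Ke}, \cite[Prop. 1.12]{RR}). After a
translation by $G_0(k)$, the optimal cocharacter $\lambda$ of $w$ belongs to
a fixed finite set. Its parabolic subgroup $P_\lambda$ contains the
stabilizer of $w$. The vector $w$ lies in the sum $W_{\geq m}$ of the
$\lambda$-weight spaces of weight at least some $m>0$. Moreover $F(w)\neq0$
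for a homogeneous $\Q$-polynomial $F$ on $W_{\geq m}$, taken from a finite
list, such that
$$
F(pw')=\chi(p)F(w')\qquad(p\in P_\lambda,\ w'\in W_{\geq m})\; .
$$
Here $\chi$ is a positive multiple of the character dual to $\lambda$.

Write $g=pg'$ with $p\in P_\lambda(\A)$ and $g'$ in a fixed compact set. By
the product formula,
$$
|\chi(p)|^{-1}=\prod_v|F(p_v^{-1}w)|_v\ll\|w\|_g^{\deg F}\; .
$$
Let $P_i$ be the maximal parabolic $k$-subgroups containing $P_\lambda$. The
character $\chi$ is a combination, with positive coefficients $c_i$, of the
characters by which $P_i$ acts on $w_{P_i}$. Hence
$|\chi(p)|^{-1}\asymp\prod_i\hgt_g(P_i)^{c_i}$, and one of these heights is
at most $\eps$ when $\eta$ is small.
\end{proof}

\begin{Lem}\label{lemnd}
Let $v$ be a finite place and $\eps>0$. There is a compact set
$\cK\subset[G]$ such that $\nu_{g,x}(\cK)\geq1-\eps$ whenever $S_x$ is
quasi-split over $k_v$ and every proper parabolic $k$-subgroup $P$ of $G_0$
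containing $S_x$ has $\hgt_g(P)>1$.
\end{Lem}

\begin{proof}
Let $W$ be $\g$, viewed over $\Q$, and let $p$ be the prime below $v$. By
Lemma \ref{lemshort} for the exterior powers of $W$, there is a fixed
$\eta\in(0,1)$ such that every $S_x$-stable subspace $\Delta\ne0$ has
$\cov_g(\Delta)\geq\eta$. The same bound holds with $g$ replaced by $g'g$,
for $g'\in\widetilde S_x(\A)$.

Choose a nilpotent element $\xi$ of ${\rm Lie}\,S_x(k_v)$ with a non-zero
component in every simple factor. The conjugates of $\xi$ span this Lie
algebra over $\Q_p$. A $\Q$-subspace $\Delta$ such that $\Delta\otimes\Q_p$
is stable under this Lie algebra is $S_x$-stable, because the smallest
$\Q$-subalgebra whose extension to $\Q_p$ contains it is an ideal meeting
every $\Q$-simple factor. There are countably many subspaces. So for almost
every $g'\in\widetilde S_x(\A)$, each subspace stable under
${\rm Ad}(g'_v)\xi$ is $S_x$-stable.

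Put $u(s)=g_v^{-1}\exp(s\xi)g_v$ for $s\in\Q_p$, and fix such a $g'$. Only
finitely many $\Delta$ have $\cov_{g'g}(\Delta)<\eta$, and for each of them
$s\mapsto\cov_{g'gu(s)}(\Delta)$ is unbounded. Thus Proposition \ref{prokt}
applies to $g'g$ for all large balls around $0$. The measure $\nu_{g,x}$ is
$u$-invariant, so Fatou's lemma gives
$$
\nu_{g,x}(\{\delta<\eps'\})\leq C(\eps'/\eta)^c\qquad(0<\eps'<\eta)\; .
$$
By Mahler's criterion, $\{\delta\geq\eps'\}$ is compact in $[G_0]$.
\end{proof}

\subsection{Equidistribution}
We need the following part of the theorem of Gorodnik and Oh, for the simply
connected group $G_0$.

\begin{Prop}\label{progo} {\bf \cite[Theorem 1.7(2)]{GO}}
Let $S_i$ be connected semisimple $k$-subgroups of $G_0$, and suppose that for
some place $v$ no $S_i$ has a $k_v$-anisotropic factor. Let
$g_i\in G_0(\A)$. Suppose that the invariant probability measures on the
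images of $[\widetilde S_i]g_i$ in $[G_0]$ converge to a probability measure
other than the Haar measure. Then there are a proper connected $k$-subgroup
$M$ of $G_0$ and elements $\gamma_i\in G_0(k)$, $g'_i\in\widetilde S_i(\A)$
such that $\gamma_iS_i\gamma_i^{-1}\subset M$ for large $i$ and
$\gamma_ig'_ig_i$ is bounded.
\end{Prop}

For $f\in C_c([G])$, put $f^\natural(g)=\int_{[G_0]}f(g_0g)\,dg_0$.

\begin{Cor}\label{corgo}
Let $v$ be a finite place, $f\in C_c([G])$ and $\eps>0$. There is $R$ such
that $|\nu_{g,x}(f)-f^\natural(g)|\leq\eps$ whenever $S_x$ is quasi-split
over $k_v$ and $(g,x)$ is not $R$-special.
\end{Cor}

\begin{proof}
Otherwise take counterexamples $(g_i,x_i)$ with $R=i$. By Lemma \ref{lemnd},
a subsequence of their periods converges to a probability measure, which is
not a translate of the Haar measure of $[G_0]$. With the notation of
Proposition \ref{progo}, the group $\gamma_i^{-1}M\gamma_i$ contains
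$S_{x_i}$. Its height for $g_i$ equals $\hgt_{\gamma_ig'_ig_i}(M)$, which is
bounded. This is a contradiction.
\end{proof}

\section{Equidistribution of rational points}\label{secproof}

Fix a non-negative function $\ph\in C_c(\Omega)$ and put
$$
N_t(g)=\int_\Omega\ph(g^{-1}\omega)\,dm_t(\omega)\; ,\qquad g\in[G]\; .
$$
Our goal is to show that $N_t(1)\to\mu(\ph)$. The Haar measure of $G(\A)^1$
and the counting measure of $U(k)$ induce a measure on the space of pairs.
Let $\Pt$ be its product with the density
$$
e^{-\langle t,\kappa\rangle}\,\ph\big(g^{-1}x,\,h(g,x)-t\big)\; .
$$
The image of $\Pt$ in $[G]$ is $N_t(g)\,dg$. We always write $y=g^{-1}x$.

The density is invariant under left translation of $g$ by $H_x(\A)^1$. This
has two consequences. First, $T(\A)^1$ acts on pairs by $z(g,x)=(z_xg,x)$,
and this action preserves $y$ and $\Pt$. Second, we can decompose the measure
of $[H_x]$ along the orbits of the normal subgroup which is the image of
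$\widetilde S_x(\A)$. This gives, for every bounded Borel function $f$ on
$[G]$,
\begin{equation}\label{eqperiods}
\int_{[G]}f(g)N_t(g)\,dg=\int\nu_{g,x}(f)\,d\Pt(g,x)\; .
\end{equation}

\subsection{The mean value}

\begin{Prop}\label{promean}
\begin{enumerate}
\item[(a)] There is $C>0$ such that $\Pt(y_v\in E)\leq C\tau_v(E)$ for all
$t\in\p$, all places $v$ and all Borel sets $E\subset X(k_v)$. In particular
the mass of $\Pt$ is bounded.
\item[(b)] $\int_{[G]}N_t(g)\,dg\to\mu(\ph)$ as $t\to\infty$.
\end{enumerate}
\end{Prop}

\begin{proof}
For $r\in\R^I$, put
$\ph^\flat(y,r)=\int_{s_I=r}e^{\langle s,\kappa\rangle}\ph(y,s)\,ds$. By
Corollary \ref{cormass}, the image of $\Pt$ in $U(\A)$ is
\begin{equation}\label{eqlaw}
\sum_{b\in\Pic H}b(y)\,\ph^\flat(y,h_I(y)-t_I)\;
|d_k|^{-n/2}\frac{L^*(\widehat H)}{L^*(\widehat G)}\prod_v\lambda_v\,d\tau_v(y_v)\; .
\end{equation}

Let $\Sigma$ be a finite set of places, containing the infinite ones, outside
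which all our data have good reduction. Let $v\notin\Sigma$, $q=q_v$ and
$b\in\Pic H$. Let $\theta_{b,v}$ be the image in $\R^I$ of
$b\,\lambda_v\tau_v$ under the local term of $h_I$. We cut $U(k_v)$ into
three parts.

On the integral points of $U$, the class $b$ and the local height are
trivial. By Lang's theorem and the formula for the order of a finite
reductive group, this part has mass $1+O(q^{-2})$.

The second part consists of the points which meet some $D\in I$
transversally, at a point of a fixed small dense open subset of $D$. The
local height is then $\log q$ times the basis vector of $D$. The value of $b$
is that of the residue $\partial_Db\in H^1(k(D),\Q/\Z)$ on the Frobenius
element of the point of contact \cite[\S3.7]{CTS}. If $\partial_Db$ is
geometrically trivial, it defines a Hecke character $\chi_{b,D}$ of $k_D$ of
finite order. Otherwise put $\chi_{b,D}=0$. By the Lang--Weil estimates, the
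mass attached to $D$ is
$$
q^{-1}\sum_w\chi_{b,D}(w)+O(q^{-3/2})\; ,
$$
where $w$ runs over the primes of $k_D$ of degree one above $v$.

The remaining points have $\tau_v$-measure $O(q^{-2})$.

Put $\Lambda_{b,D}=\sum_{\mathfrak a}\chi_{b,D}(\mathfrak a)
N\mathfrak a^{-1}\delta_{\log N\mathfrak a}$, where $\mathfrak a$ runs over
the ideals of $k_D$ prime to $\Sigma$. If $\chi_{b,D}=0$, this is $\delta_0$.
Comparing Euler factors, we see that the convolution of all the
$\theta_{b,v}$, $v\notin\Sigma$, is
\begin{equation}\label{eqconv}
\sigma_b*\bigotimes_{D\in I}\Lambda_{b,D}\; ,
\end{equation}
where $\sigma_b$ is a complex measure whose total variation is bounded
independently of $\Sigma$.

By the counting of ideals in ray classes, the total variation of
$\Lambda_{b,D}$ on unit intervals is bounded, independently of $\Sigma$. So
the total variation of \eqref{eqconv} on unit cubes is bounded. Enlarge
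$\Sigma$ to contain $v$, and integrate \eqref{eqlaw} over the places outside
$\Sigma$ first. This proves (a).

For (b), we may assume by (a) that $\ph$ depends only on $s$ and on the $y_v$
with $v\in\Sigma$. Translate $\Lambda_{b,D}$ by $-r$ and let $r\to+\infty$.
If $\chi_{b,D}$ is the trivial character, the limit is Lebesgue measure times
the residue at $1$ of the partial zeta function $\zeta^\Sigma_{k_D}$.
Otherwise the limit is $0$. All the coordinates of $t_I$ tend to $+\infty$.
By dominated convergence, the term $b$ of \eqref{eqlaw} tends to $0$ unless
all the residues of $b$ vanish, that is, unless $b\in\Br X$.

If $b\in\Br X$, then $b$ is trivial on $X(k_v)$ for $v\notin\Sigma$, and the
mass of $\sigma_b$ is
$\prod_{v\notin\Sigma}\lambda_v\tau_v(X(k_v))\prod_D\zeta_{k_D,v}(1)^{-1}$.
By \eqref{eqpic} over $\bar k$, the $L$-function of $\Pic X_{\bar k}$ is
$\prod_D\zeta_{k_D}$ times the quotient of those of $\widehat H$ and
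$\widehat G$. So the term $b$ tends to
$$
\int_{X(\A)\times\p}b(y)\,\ph(y,s)\,e^{\langle s,\kappa\rangle}\,d\tau(y)\,ds\; .
$$
By Proposition \ref{probr}(a), these classes $b$ represent $\Br X/\Br k$.
\end{proof}

Applying (a) to a function which is at least $1$ on a large compact set, we
get that for every compact $E\subset\Omega$,
\begin{equation}\label{equpper}
\sup_{t\in\p}\,m_t(E)<\infty\; .
\end{equation}

We record one more consequence. For almost all $v$, the group $S$ is
quasi-split over $k_v$ and the integral points of $U$ form one orbit under
the integral points of $G$. The other points of $X(k_v)$ have measure
$O(1/q_v)$. Hence, uniformly in $t$,
\begin{equation}\label{eqqs}
\Pt(S_x\text{ is not quasi-split over }k_v)\ll 1/q_v\; .
\end{equation}

\subsection{Subgroups normalized by the stabilizer}

\begin{Lem}\label{lemnormal}
Let $\cO$ be the conjugacy class of a proper connected $k$-subgroup of $G_0$,
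and let $R>0$. Consider the pairs $(g,x)$ for which some $M\in\cO(k)$
contains $S_x$, is normalized by $H_x$, and has $\hgt_g(M)\leq R$. The
$\Pt$-measure of this set tends to $0$ as $t\to\infty$.
\end{Lem}

\begin{proof}
Write $x=\gamma x_0$ with $\gamma\in G(\bar k)$. The group
$M_0=\gamma^{-1}M\gamma$ does not depend on $\gamma$, so it is defined over
$k$. It is a $T$-fixed point of $\cO_S$. By Lemma \ref{lemfix}(a) there are
finitely many such points, and we may fix $M_0$.

Let $V$ be the exterior power of $\g$ containing $w_{M_0}$. The map
$gx_0\mapsto[gw_{M_0}]$ is an equivariant $k$-morphism $U\to\mathbb P(V)$.
It sends $x$ to $[w_M]$, and it is not constant by Lemma \ref{lemfix}(c). It
extends to $X$ outside a closed subset $Y$ of codimension at least $2$. It is
therefore given by a non-zero effective class $L\in\Pic X$ and a
$G$-invariant section $\sigma$ of $L\otimes V$ which vanishes only on $Y$.
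Writing $\sigma(x)=\ell\otimes w_M$ and applying $g_v^{-1}$, we get
$$
\log\hgt_g(M)=\langle h(g,x),L\rangle+\sum_v\log\|\sigma(y_v)\|_v\; .
$$
On the support of $\Pt$, the first term is $\langle t,L\rangle+O(1)$, which
tends to $+\infty$.

For almost all $v$, we have $\|\sigma(y_v)\|_v=1$ unless $y_v$ reduces into
$Y$, and such points have $\tau_v$-measure $O(q_v^{-2})$. For every $v$, the
set $Y(k_v)$ is $\tau_v$-null. By Proposition \ref{promean}(a), for each
$\eps>0$ the second term is bounded below, uniformly in $t$, outside a set
of $\Pt$-measure $\eps$.
\end{proof}

\begin{Cor}\label{cortight}
For every $\eps>0$ there is a compact set $\cK\subset[G]$ such that
$\limsup_{t\to\infty}\Pt(g\notin\cK)\leq\eps$.
\end{Cor}

\begin{proof}
There are finitely many classes of parabolic subgroups. By Lemmas
\ref{lemfix}(b) and \ref{lemnormal}, the pairs for which a proper parabolic
$P\supset S_x$ has $\hgt_g(P)\leq1$ have measure tending to $0$. Choose $v$
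large in \eqref{eqqs}, and apply Lemma \ref{lemnd} and \eqref{eqperiods}.
\end{proof}

\subsection{Arbitrary subgroups}
A subgroup which contains $S_x$ but is not normalized by $H_x$ does not
define a morphism on $U$. We exclude such subgroups by moving them with the
torus $T$.

\begin{Prop}\label{prospecial}
For every $R$, the $\Pt$-measure of the set of $R$-special pairs tends to $0$
as $t\to\infty$.
\end{Prop}

\begin{proof}
Let $\cK\subset G(\A)^1$ be compact and $M$ a proper connected $k$-subgroup
of $G_0$. Let $E(M)$ be the set of pairs which have a representative $(g,x)$
with $g\in\cK$ and $S_x\subset M$. By Northcott's theorem, only finitely many
$M$ have $\hgt_g(M)\leq R$ for some $g\in\cK$. By Corollary \ref{cortight},
it is thus enough to show that $\Pt(E(M))\to0$. We argue by induction on
$\dim M$. The set $E(M)$ is empty when $\dim M<\dim S$.

Choose a finite place $v$ at which $T$ splits, and a compact subset $Q$ of
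$U(k_v)\times\prod_{w\mid\infty}U(k_w)$. Let $E$ be the set of pairs which
have a representative $(g,x)$ such that
$$
g\in\cK,\qquad S_x\subset M,\qquad H_x\text{ does not normalize }M,\qquad
(y_v,y_\infty)\in Q\; .
$$
We call such a representative {\it adapted}. By Lemma \ref{lemnormal} and
Proposition \ref{promean}(a), it suffices to show that $\Pt(E)\to0$ for
every $Q$.

Let $\cO$ be the conjugacy class of $M$. Let $\cZ\subset\cO\times U$ be the
set of $(M',y')$ such that $M'$ contains $S_{y'}$ and is not normalized by
$H_{y'}$. By Lemma \ref{lemfix}(a), $\cZ$ is closed, and its fiber over
$x_0$ is a finite disjoint union of closed $T$-orbits of positive dimension.
The torus $T$ acts on $\cZ$ by $z(M',y')=(z_{y'}^{-1}M'z_{y'},y')$.

Choose a cocharacter $\lambda$ of $T$ which is non-constant on each of these
orbits, and a uniformizer $\varpi$ of $k_v$. The element $\lambda(\varpi)$
acts on each orbit as a translation of a torus, generating an infinite
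discrete group. After a finite extension of $k_v$, the map $\cZ\to U$ is
trivial near any given point. Hence the powers of $\lambda(\varpi)$ act
properly on $\cZ(k_v)$.

For an adapted representative, the point
$$
\zeta(g,x)=(g_v^{-1}Mg_v,\;y_v)
$$
lies in a fixed compact subset $\cK'$ of $\cZ(k_v)$. Choose $j_0\geq1$ such
that $\lambda(\varpi)^j\cK'$ does not meet $\cK'$ for $j\geq j_0$. Choose
$z\in T(\A)^1$ with $z_v=\lambda(\varpi)$ and $z_w=1$ at the other finite
places. We claim that
\begin{equation}\label{eqdisjoint}
\Pt(E\cap z^{-j}E)\to0\qquad\text{for each }j\geq j_0\; .
\end{equation}

Let $(g,x)$ be adapted, and suppose that $z^j(g,x)$ lies in $E$. Then
$(\gamma z_x^jg,\gamma x)$ is adapted for some $\gamma\in G(k)$. Since
$g\in\cK$ and $(y_v,y_\infty)\in Q$, the element $z_x^j$ lies in a compact
set depending only on $j$. So $\gamma$ belongs to a finite set. If $\gamma$
normalized $M$, we would have
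$$
\zeta(\gamma z_x^jg,\gamma x)=\lambda(\varpi)^j\,\zeta(g,x)\; ,
$$
contradicting the choice of $j_0$. Therefore
$M'=(M\cap\gamma^{-1}M\gamma)^\circ$ has smaller dimension than $M$. It
contains $S_x$, so our pair lies in $E(M')$. The induction hypothesis gives
\eqref{eqdisjoint}.

For any $J\geq1$, the sets $z^{-ij_0}E$, $1\leq i\leq J$, all have measure
$\Pt(E)$, and their pairwise intersections have measure tending to $0$. The
mass of $\Pt$ is bounded, so $\limsup\Pt(E)\ll1/J$.
\end{proof}

\subsection{Proof of Theorem \ref{thmulti}}\label{secmulti}
By \eqref{equpper}, it is enough to consider a sequence $t\to\infty$ along
which $m_t$ converges to a measure $m$. Put
$F(g)=\int\ph(g^{-1}\omega)\,dm(\omega)$. This is a continuous function on
$[G]$, and $N_t\to F$ uniformly on compact sets. By Corollary \ref{cortight},
$N_t\,dg$ converges to $F\,dg$ against all bounded continuous functions.
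Hence Proposition \ref{promean}(b) gives
\begin{equation}\label{eqaverage}
\int_{[G]}F(g)\,dg=\mu(\ph)\; .
\end{equation}

Let $f\in C_c([G])$. By \eqref{eqperiods}, \eqref{eqqs}, Corollary
\ref{corgo} and Proposition \ref{prospecial}, we have
$\int(f-f^\natural)N_t\,dg\to0$. Thus $\int fF=\int f^\natural F$ for all
$f$, and $F$ is $G_0(\A)$-invariant. By \eqref{eqab}, $F$ is a continuous
function on $[\Gab]$.

Since $\Pt$ is $T(\A)^1$-invariant, $F$ is invariant under the image of $[T]$
in $[\Gab]$. By (A), the map $T\to\Gab$ is surjective. So this image contains
the $e$-th powers for some $e\geq1$, and hence the identity component of the
compact group $[\Gab]$.

It remains to show that the other components do not matter. Let $\eps>0$.
There is an open subgroup of $[\Gab]$ on which $|F-F(1)|\leq\eps$. Write
$\Gab=\prod_i\Res_{k_i/k}\mathbb G_m$. By the existence theorem of class
field theory, there are finite extensions $k'_i/k_i$ such that the norm map
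$$
A'=\prod_i\Res_{k'_i/k}\mathbb G_m\longrightarrow\Gab
$$
sends $[A']$ into this subgroup. The kernel of the norm map is a torus. So
$G'=G\times_{\Gab}A'$ is a quasi-trivial group, and it is an extension of $G$
by a central torus. It acts on $X$ and satisfies (A) and (B).

The measures $m_t$, $m$ and $\mu$ do not depend on the acting group.
Therefore \eqref{eqaverage} also holds for $G'$: the mean value of the
pull-back of $F$ to $[G']$ is $\mu(\ph)$. This pull-back is within $\eps$ of
$F(1)=m(\ph)$. Hence $m=\mu$. \qed

\subsection{Proof of Theorem \ref{thmain}}\label{seccount}
We have $\log\mathsf H(x)=\langle h(x),\kappa\rangle+\xi(x)$ for a continuous
function $\xi$ on $X(\A)$, and $\tau_{\mathsf H}=e^{-\xi}\tau$. We may assume
$f\geq0$. Choose $\psi\geq0$ in $C_c(\p)$ with integral $1$. For $r\in\R$,
let $\ph_r(x,s)$ be $f(x)\psi(s)$ if
$\langle s,\kappa\rangle+\xi(x)\leq r$, and $0$ otherwise. Then
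\begin{equation}\label{eqcount}
\sum_{\mathsf H(x)\leq B}f(x)=\int_\p e^{\langle t,\kappa\rangle}\,
m_t\big(\ph_{\log B-\langle t,\kappa\rangle}\big)\,dt\; .
\end{equation}
The function $\ph_r$ vanishes when $r$ is very negative, and $m_t(\ph_r)$ is
bounded by \eqref{equpper}. The discontinuities of $\ph_r$ are $\mu$-null, so
$m_t(\ph_r)\to\mu(\ph_r)$ as $t\to\infty$.

The slice $\langle t,\kappa\rangle=u$ of $\cC$ has volume
$\alpha(X)u^{\rho-1}$, which is finite by Lemma \ref{lemcone}(b). Given
$\eps>0$, choose closed cones $\cC_1\subset\cC\subset\cC_2$ whose slices at
$u=1$ are compact and have volumes within $\eps$ of $\alpha(X)$. We take
$\cC_1\smallsetminus\{0\}$ in the interior of $\cC$, and $\cC_2$ defined by
finitely many effective classes. By Lemma \ref{lemcone}(c), the integrand in
\eqref{eqcount} is supported in a fixed translate of $\cC_2$. So the $t$
outside $\cC_1$ contribute $O(\eps B(\log B)^{\rho-1})$ for large $B$.

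On $\cC_1$, put $r=\log B-\langle t,\kappa\rangle$. By dominated convergence,
the contribution of $\cC_1$ divided by $B(\log B)^{\rho-1}$ tends to
$$
(\alpha(X)+O(\eps))\int_\R e^{-r}\mu(\ph_r)\,dr
=(\alpha(X)+O(\eps))\,\beta(X)\int_{X(\A)^{\Br}}fe^{-\xi}\,d\tau\; .
$$
Letting $\eps\to0$ ends the proof. \qed

\subsection{Other line bundles}
Suppose now that $U$ is the quotient of a connected semisimple group by a
connected semisimple subgroup $H$ with finite centralizer. Then $\Pic U$ is
finite, so the classes $D\in I$ form a basis of $\Pic X\otimes\Q$ and
$\p=\R^I$.

Every $H$-fixed vector in a representation has a closed orbit. Otherwise, by
\cite{Ke}, $H$ would lie in a proper parabolic subgroup, hence in a Levi
subgroup, and its centralizer would be infinite. So a non-zero $G$-stable
space of functions on $U$ cannot vanish along any $D$. It follows that the
effective cone is spanned by the $D\in I$.

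Let $L=\sum l_DD$ be a big line bundle, so that all $l_D>0$, and let
$\mathsf H_L$ be the height given by an adelic metric on $L$. Put
$$
a=\max_D\kappa_D/l_D\; ,\qquad J=\{D\in I\mid\kappa_D<a\,l_D\}\; .
$$

\begin{Thm}\label{thbig}
Assume that every regular function on $U$ with poles only along the divisors
of $J$ is constant. This holds for all $L$ if $H$ is a maximal connected
$k$-subgroup. Then there is $c>0$ such that
$$
\#\{x\in U(k)\mid\mathsf H_L(x)\leq B\}\sim c\,B^a(\log B)^{|I|-|J|-1}\; .
$$
\end{Thm}

\begin{proof}
If $H$ is maximal, a non-constant equivariant map from $U$ to a
representation is finite onto a closed orbit. So it has a pole along every
$D$. As $J\neq I$, the assumption holds.

Now let $t_D=0$ for $D\in J$ and $t_D\to+\infty$ for $D\notin J$. The way in
which $t$ goes to infinity was used only in Lemma \ref{lemnormal} and in
Proposition \ref{promean}(b).

The class which appears in Lemma \ref{lemnormal} is effective and has two
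independent sections. By assumption it has a positive coefficient at some
$D\notin J$. So that lemma still holds.

In \eqref{eqconv}, the factors with $D\in J$ are no longer translated. Hence
the mean of $N_t$ still has a limit, which does not depend on the sequence.
Only the classes $b$ unramified along all $D\notin J$ contribute to it. This
limit is not always zero. Indeed, let $\ph$ be supported where $y_v$ is close
to $x_0$ for $v\in\Sigma$ and $s_D$ is close to $h_I(x_0)_D$ for $D\in J$,
with $\ph$ positive at some such point. Then $y_v$ does not meet the divisors
of $J$ for $v\notin\Sigma$. So all these classes $b$ take the value $1$, and
each gives the same positive contribution.

The argument of section \ref{secmulti} now shows that $m(\ph)$ is the limit,
as the extensions $k'_i$ grow, of the limiting means over $[G']$. So $m_t$
converges to a non-zero measure $m$ which does not depend on the sequence.
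Translating $t$ in $\R^{I\smallsetminus J}$, we find that
$m=m^0\otimes e^{\langle s,\kappa\rangle}ds$, where
$s\in\R^{I\smallsetminus J}$ and $m^0\ne0$ is a measure on $X(\A)\times\R^J$.

Write $\log\mathsf H_L(x)=\langle h(x),L\rangle+\xi(x)$. We count as in
section \ref{seccount}, integrating only over $t\in\R^{I\smallsetminus J}$,
where $\kappa$ and $aL$ agree. By \eqref{equpper}, the points whose
$J$-coordinates lie in a unit cube at $r\in\R^J$ contribute
$$
O\big(e^{-\langle r,\,aL-\kappa\rangle}B^a(\log B)^{|I|-|J|-1}\big)\; .
$$
These coordinates are bounded below and $aL-\kappa$ is positive on $J$, so
the bounds are summable. By dominated convergence we get the formula, with
$c$ a positive multiple of the finite integral
$\int e^{-a(\xi(x)+\langle r,L\rangle)}\,dm^0(x,r)$.
\end{proof}

\section{Examples}\label{secexamples}

\subsection{Semisimple stabilizers}
We prove Corollary \ref{corss}. The group $C=Z_G(H)^\circ$ is reductive. The
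group $G'=G\times C$ acts on $G/H$ with the connected reductive stabilizer
$$
H'=\{(hc,c)\mid h\in H,\ c\in C\}\; .
$$
Condition (A) holds because $G$ is transitive. The group $[H',H']$ is
generated by $H\times1$ and the diagonal copy of $[C,C]$. Its connected
centralizer in $G'$ is $Z(C)^\circ\times Z(C)^\circ$, which lies in
$H'Z(G')$. So (B) holds, and Theorem \ref{thmain} applies.

For $H=1$ we get all bi-equivariant compactifications of $G$. For $G$
embedded diagonally in $G^n$, $n\geq2$, we get all compactifications of
$G^n/G$.

\subsection{Symmetric spaces}
Let $G$ be semisimple, $\sigma$ a non-trivial $k$-involution and
$H=(G^\sigma)^\circ$. To check (B), we may work over $\bar k$ and assume that
the symmetric pair is irreducible. Then $H$ is maximal among proper connected
reductive subgroups. So the reductive group $S\,Z_G(S)^\circ$ is $H$ or $G$.
In the first case (B) holds. In the second case $S$ is normal, hence trivial,
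and the pair is ${\rm SL}_2/\text{torus}$.

Thus Theorem \ref{thmain} covers all $k$-forms of all the other symmetric
spaces with connected stabilizer, including the anisotropic forms.

\subsection{Two non-spherical examples}
The component of the Hilbert scheme of $\mathbb P^3$ which contains the
twisted cubics is smooth of dimension $12$ \cite{PS}, and has Picard rank
$2$ \cite{EPS}. Its open orbit is ${\rm PGL}_4/{\rm PGL}_2$. It is not
spherical, since a Borel subgroup has dimension $9$. The stabilizer is not
maximal, since it lies in ${\rm PGSp}_4$, but its centralizer is trivial.
Hence {\it the number of smooth twisted cubics over $k$ of anticanonical
height at most $B$ is asymptotic to $cB\log B$, where $c$ is Peyre's
constant}.

Next let $H$ be the stabilizer in ${\rm SL}_n$ of a decomposition
$k^n=V_1\oplus\cdots\oplus V_r$, with $r\geq2$. Condition (B) holds as soon
as at most one $V_i$ is a line. The theorem then applies to every smooth
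equivariant blow-up of the product of the $r$ Grassmannians along its
boundary. For $r\geq3$ these varieties are not spherical under ${\rm SL}_n$.

\subsection{On the hypotheses}
Theorem \ref{thmulti} fails on the boundary of the cone $\cC$. For instance,
let $X=\mathbb P^n\times\mathbb P^n$ be the space of pairs formed by a point
and a hyperplane, with $n\geq2$. If the first height stays bounded, the
points lie on finitely many fibers of the first projection.

The proof gives no error term. It does not treat disconnected stabilizers,
for which Proposition \ref{probr} fails. Nor does it treat the case where $H$
is a maximal torus, or the compactifications to which a positive-dimensional
centralizer does not extend. In these last two cases, Lemma \ref{lemfix} is
no longer available.

\end{document}
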